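\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,a4wide,hyperref}

\swapnumbers
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newcommand{\rem}{\medskip\noindent\textit{Remark: }}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dg}{\mathrm{diag}}
\newcommand{\g}{\mathfrak g}
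\newcommand{\n}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\BC}{\mathcal B}
\newcommand{\OC}{\mathcal O}
\newcommand{\RC}{\mathcal R}
\newcommand{\HS}{\mathscr H}
\newcommand{\HB}{\mathbf H}
\newcommand{\HH}{\mathrm H}
\newcommand{\Vm}{\mathbb V}
\newcommand{\Km}{\mathbb K}
\newcommand{\Bm}{\mathbb B}
\newcommand{\Lm}{\mathbb L}
\newcommand{\tr}{\mathsf t}
\newcommand{\eps}{\epsilon}

\title[Degrees and weights for local Shimura varieties]{On a symmetry between degrees and weights in the cohomology of local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the cohomology of the Lubin--Tate tower, which Boyer computed from the intermediate extensions of the Harris--Taylor local systems, the Zelevinsky involution reverses the order of the degrees. We show that, at Iwahori level, this is one case of a symmetry which holds for every unramified group, every cocharacter and every isocrystal. In the basic case, if degrees and Frobenius weights are counted from the middle, the part of degree $i$ and weight $j$ is the Aubert dual, up to an unramified twist, of the part of degree $i-j$ and weight $-j$ for the opposite datum. The same holds for all basic affine Deligne--Lusztig varieties. It follows that the weights of a basic local Shimura variety are bounded by the degree, and that its middle cohomology is the mirror image of the pure part of its total cohomology. The proof rests on the fact that the stack of unipotent Langlands parameters is its own linear Koszul dual.
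\end{abstract}

\maketitle

\section*{Introduction}

The cohomology of a local Shimura variety is much better understood as an alternating sum than in each degree. Yet the individual groups are what enters the spectral sequences used to study torsion or Ihara's lemma, as in \cite{Bo2}. The earlier work which bears on this paper is the following.
\begin{itemize}
\item For the Lubin--Tate tower, Boyer \cite{Bo1} computed every group, together with the stalks of the intermediate extensions of the Harris--Taylor local systems. The answer runs from a Steinberg representation in the middle degree to a Speh representation in the top degree, and the Zelevinsky involution reads it backwards. Dat \cite{Dat} observed that this involution also exchanges the roles of the monodromy and Lefschetz operators.

\item For a general datum, Fargues and Scholze \cite{FS} proved that Hecke operators are compatible with Bernstein--Zelevinsky duality. That duality is contravariant and concerns the whole complex. It does not identify one cohomology group with another.

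\item Zhu \cite{Zhu}, taking the trace of Frobenius on Bezrukavnikov's equivalence \cite{Bez}, expresses the groups at Iwahori level as extension groups of coherent sheaves on the stack of Langlands parameters; see also \cite{BCHN,YZ}.

\item For finite reductive groups, Dudas and Malle \cite{DM} and Eteve \cite{Et} studied the Alvis--Curtis dual of the intersection cohomology of Deligne--Lusztig varieties, in the Grothendieck group.

\item Symmetries which shift the degree by the weight are known as curious Poincar\'e dualities \cite{HRV}. Galashin and Lam \cite{GL} derived one for Richardson varieties from the Koszul duality of \cite{BGS,BY}, and Oblomkov and Rozansky \cite{OR} gave one for link homology.
\end{itemize}

We prove that the pattern seen in the Lubin--Tate tower is a general law. Let $(G,b,\mu)$ be a basic local Shimura datum of dimension $d$, with $G$ unramified. Write $\HH^i(G,b,\mu)$ for the vectors of $H_c^{d+i}(d/2)$ fixed by Iwahori subgroups of the two groups which act, and let a subscript $j$ denote the part of Frobenius weight $j$. Theorem \ref{theo-main} says that
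$$\HH^i(G,b,\mu)_j\ \simeq\ \text{Aubert dual of }\ \HH^{i-j}(G^-,b^{-1},\mu^{-1})_{-j}$$
as modules over both Hecke algebras, up to an unramified twist. Here $G^-$ is the unramified group on whose root datum Frobenius acts by the inverse automorphism, so that $G^-=G$ for split and unitary groups. The cocharacter need not be minuscule. There are versions for affine Deligne--Lusztig varieties, for non-basic $b$, and for the costalks of extensions by zero from Newton strata. One consequence, Corollary \ref{coro-weights}, is that $\HH^i$ has weights at most $i$. This is the bound satisfied by varieties over a finite field, and it fails in general for varieties with bad reduction.

The main tool is the linear Koszul duality of Mirkovi\'c and Riche \cite{MR1}. In \cite{MR2}, following \cite{EM}, they used it to lift the Iwahori--Matsumoto involution to the coherent affine Hecke category. Related dualities and Fourier transforms on Vogan varieties appear in \cite{BCHN2,BK,AO}. The new steps are to apply this duality to the whole stack of parameters, to show that it preserves the objects attached to Newton strata, and to compute its effect on the Hecke algebras of all the inner forms.

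The coefficients are $\overline{\mathbb Q}_l$ and the level is Iwahori throughout. We prove nothing about torsion or about Ihara's lemma. For non-basic $b$ we identify the involution on the side of $G$ only.

The groups are defined in \S\ref{para-groups} by means of central sheaves, and the main theorem is stated in \S\ref{para-statement}. The isomorphisms are constructed in \S\ref{para-par}. In \S\ref{para-invol} we identify the involution and draw consequences. The appendix recalls linear Koszul duality in the form that we use.

\tableofcontents

\section{Cohomology at Iwahori level}

\subsection{Reminders on the stack of isocrystals}\label{para-isoc}

Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$. Let $\Lambda=\overline{\mathbb Q}_l$ with $l\nmid q$, and fix $q^{1/2}\in\Lambda$. Let $G_0$ be a pinned split reductive group over $\OC_F$, and $\theta$ a pinned automorphism of finite order. We fix an even integer $m>0$ with $\theta^m=1$.

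\begin{nota}
Let $LG$ be the perfect loop group of $G_0$ over $\overline{\mathbb F}_q$, let $\Iw$ be its standard Iwahori subgroup, and let $\sigma_0$ be its split Frobenius, which is an automorphism. For $\eps=\pm$ we put $\sigma_\eps=\theta\sigma_0^{\eps}$. We write $G$ and $G^-$ for the unramified groups with Frobenius $\sigma_+$ and $\sigma_-^{-1}$.

The Iwahori--Weyl group is $\widetilde W=W_{\mathrm{aff}}\rtimes\Omega$, with length function $\ell$, and $W$ is the finite Weyl group. We choose representatives $\dot w\in G_0(F)$.
\end{nota}

We use the sheaf theory of \cite{Zhu}. Let $\HS$ be the category of constructible complexes with bounded support on $\Iw\backslash LG/\Iw$, with convolution $*$. A Weil sheaf will mean a Weil sheaf for $\sigma_0^m$. We need the following ones.
\begin{itemize}
\item For $w\in\widetilde W$, the extensions $\Delta_w$ and $\nabla_w$, by $!$ and by $*$, of $\omega[-\ell(w)](-\ell(w)/2)$ from the cell of $w$, where $\omega$ is the dualizing complex.
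\item The Wakimoto sheaves $\mathcal W_\lambda$. They are multiplicative in the cocharacter $\lambda$ and equal to $\nabla_\lambda$ for $\lambda$ dominant.
\item The central sheaves $Z_V$ attached to the representations $V$ of the dual group $\check G$, with the Satake sheaves normalized to have weight $0$.
\end{itemize}

\begin{defi}
A \emph{braid sheaf} is a convolution of finitely many $\Delta_w$ and $\nabla_w$.
\end{defi}

By Bernstein's presentation of the extended affine braid group, a braid sheaf is isomorphic, as a Weil sheaf, to a convolution of sheaves $\mathcal W_\lambda$, $\Delta_s$ and $\nabla_s$, with $s$ a simple reflection of $W$.

Consider the correspondence
$$\Iw\backslash LG/\Iw\xleftarrow{\ \delta\ }LG/\Ad_{\sigma_\eps}\Iw\xrightarrow{\ \mathrm{Nt}\ }\Isoc^\eps:=LG/\Ad_{\sigma_\eps}LG,$$
and put $\Ch^\eps=\mathrm{Nt}_*\delta^!$. Thus $\Isoc^+$ is the stack of $G$-isocrystals. Since $Z_V$ is central, it defines a Hecke functor $T_V$ on the category generated by the image of $\Ch^\eps$, with $T_V\Ch^\eps(A)=\Ch^\eps(Z_V*A)$.

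\rem The map $g\mapsto g^{-1}$ identifies the correspondence for $\eps=-$ with the usual correspondence for $G^-$. It reverses convolution, and it takes $\Delta_w$, $\nabla_w$ and the central object $Z_V$ to $\Delta_{w^{-1}}$, $\nabla_{w^{-1}}$ and $Z_{V^\vee}$. So the sign $\eps=-$ is a way of writing the opposite datum, and results known for $\eps=+$ hold for both signs.

\subsection{The cohomology groups}\label{para-groups}

\begin{nota}
For Weil sheaves $A,B\in\HS$ we put
$$\Hom^i_\eps(A,B)=\Hom(\Ch^\eps A,\Ch^\eps B[i]).$$
We write $\Hom^i_\eps(A,B)_j$ for the subspace on which the geometric Frobenius of $\mathbb F_{q^m}$ acts by $q^{mj/2}$.
\end{nota}

For the sheaves that we consider, $\Hom^i_\eps(A,B)$ is the sum of these subspaces, by Corollary \ref{coro-L}.

Let $x\in\widetilde W$ be $\theta$-straight; every isocrystal is represented by such an $\dot x$. Let $i_x$ be the inclusion of its Newton stratum, and $J_x$ the $\sigma_\eps$-centralizer of $\dot x$, with Iwahori subgroup $I_x$. By \cite[\S\S3--4]{Zhu},
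$$\Ch^\eps(\Delta_x)=i_{x!}\,\ind_{I_x}^{J_x}\Lambda\,[-\ell(x)](-\ell(x)/2),$$
where $\ind$ is compact induction. Hence
\begin{equation}\label{eq-stalk}
\Hom^i_\eps(\Delta_x,B)=H^{i+\ell(x)}\bigl(i_x^!\Ch^\eps B\bigr)(\ell(x)/2)^{I_x}.
\end{equation}

The basic isocrystals are given by the elements $\tau\in\Omega$, and their strata are closed.

\begin{nota}
For $\tau\in\Omega$, put $\Pi^\eps_\tau=\Ch^\eps(\Delta_\tau)$. Its endomorphisms lie in degree $0$ and weight $0$, and they form the Iwahori--Hecke algebra $\HB_\tau$ of $J_\tau$. This algebra has a basis $(T_w)$ indexed by $\widetilde W^{\tau\theta}=W_{\mathrm{aff}}^{\tau\theta}\rtimes\Omega^\theta$, and it is the same for both signs.

The Coxeter generators of $W_{\mathrm{aff}}^{\tau\theta}$ are the longest elements $w_K$, where $K$ runs over the $\tau\theta$-orbits of affine simple reflections which generate a finite group $W_K$. We put $T_K=T_{w_K}$ and $q_K=q^{\ell(w_K)}$.
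\end{nota}

\begin{defi}
For $\tau,\tau'\in\Omega$, we put
$$\HH^i_\eps(\tau,\tau',V)=\Hom(\Pi^\eps_\tau,T_V\Pi^\eps_{\tau'}[i]),\qquad \HH^i_\eps(\tau,w)=\Hom^i_\eps(\Delta_\tau,\nabla_w).$$
The first is an $(\HB_{\tau'},\HB_\tau)$-bimodule, and the second is a right $\HB_\tau$-module.
\end{defi}

By base change, $\HH^i_+(\tau,w)=H^{\mathrm{BM}}_{\ell(w)-i}(X_w(\dot\tau))(-\ell(w)/2)^{I_\tau}$. Here $X_w(\dot\tau)$ is the affine Deligne--Lusztig variety, and its Borel--Moore homology is the colimit over its quasi-compact closed subsets.

\rem Let $\mathcal M_I$ be the generic fibre, of dimension $d$, of an Iwahori-level Rapoport--Zink space for $(G,\dot x,\mu)$. It is the increasing union of the tubes of the proper closed subsets $Y$ of the reduced locus. The compactly supported cohomology of such a tube is the cohomology of the nearby cycles with supports in $Y$, cf.\ \cite{Ber}, and the nearby cycles of the local model are $Z_{V_\mu}$. Thus $i_x^!\Ch^+Z_{V_\mu}=R\Gamma_c(\mathcal M_I,\Lambda)[d](d/2)$, and
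$$\HH^i_+(\tau,1,V_\mu)=H^{d+i}_c(\mathcal M_I,\Lambda)(d/2)^{I_\tau}$$
is the group of the introduction. For $p$-adic $F$, the comparison of central sheaves with nearby cycles, and that of the Hecke actions, are the ones used in \cite[Remark 5.2 and \S6]{Zhu} and \cite{YZ}. We use this dictionary only to interpret the results.

\subsection{Statement in the basic case}\label{para-statement}

\begin{theo}\label{theo-main}
For each $\tau\in\Omega$ there is a character $\chi_\tau$ of $\Omega^\theta$ with the following property. Let $\alpha_\tau$ be the automorphism of $\HB_\tau$ given by
$$\alpha_\tau(T_K)=-q_KT_K^{-1},\qquad \alpha_\tau(T_\omega)=\chi_\tau(\omega)T_\omega\quad(\omega\in\Omega^\theta).$$
Then for all $\tau,\tau'\in\Omega$, all $V$, all $w\in\widetilde W$ and all $i,j\in\mathbb Z$, there are isomorphisms
$$\HH^i_+(\tau,\tau',V)_j\simeq\HH^{i-j}_-(\tau,\tau',V)_{-j},\qquad \HH^i_+(\tau,w)_j\simeq\HH^{i-j}_-(\tau,w)_{-j},$$
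which are semilinear for $(\alpha_{\tau'},\alpha_\tau)$ and for $\alpha_\tau$ respectively.
\end{theo}

\rem By \cite{Ka}, twisting by $\alpha_\tau$ is Aubert duality followed by an unramified twist. If $\theta^2=1$, then $G^-=G$ and the pinned Chevalley involution takes $(\tau^{-1},\tau'^{-1},V^\vee)$ back to $(\tau,\tau',V)$. The first isomorphism is then a symmetry of the cohomology of a single space, with $\alpha_\tau$ composed with a diagram automorphism.

The isomorphisms come from the following more general statement.

\begin{prop}\label{prop-main}
For all braid sheaves $A,B$ and all $V$ there are isomorphisms
$$\Km:\Hom^i_+(A,Z_V*B)_j\xrightarrow{\ \sim\ }\Hom^{i-j}_-(A,Z_V*B)_{-j}.$$
For $V=\mathbf 1$, $A=B$ and $i=j=0$, they are isomorphisms of algebras. In general they are semilinear with respect to these isomorphisms of algebras for $A$ and for $B$.
\end{prop}

Taking $A=B=\Delta_\tau$ gives an automorphism $\alpha_\tau$ of $\HB_\tau$. To deduce the theorem it remains to compute it, which we do in Propositions \ref{prop-refl} and \ref{prop-omega}.

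\section{On the stack of unipotent parameters}\label{para-par}

\subsection{Reminders}

We use the notation of the appendix: the graded categories $\Coh^{\gr}$, the shift of weights $\langle1\rangle$, the duality $\kappa$, the graded determinant $\Det$ and the transfer functors $\tr$. All coherent sheaves are $\check G$-equivariant.

Let $\g$ be the Lie algebra of $\check G$, with a non-degenerate symmetric form invariant under $\check G\rtimes\langle\theta\rangle$. On the flag variety $\BC$ we have the bundles $\n\subset\bb$, with $\bb=\n^\perp$, and the universal Cartan algebra $\ft=\bb/\n$. Put $N=\dim\BC$ and $r=\dim\ft$. On a power of $\BC$, an index shows from which factor a bundle is pulled back.

We give $U=\g\oplus\g$ the form $(x_1,y_1)-(x_2,y_2)$. The diagonal $D\subset U$ is then its own orthogonal.

\begin{nota}
Let $\fa$ be $\n$ or $\bb$, and let $c\in\Lambda^\times$ not be a root of unity.
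\begin{itemize}
\item Over $\BC^2$, the Steinberg scheme is the derived intersection $\St_\fa=D\times_U(\fa_1\oplus\fa_2)$. The unit for convolution is the structure sheaf $\OC_{\dg}$ of the total space of $\fa$ over the diagonal.
\item Over the coset $\check G\theta$, let $\Gamma_c\subset U$ be the graph of $c\Ad_g$, and put $\Par_c=D\times_U\Gamma_c$. It classifies the pairs $(g,x)$ with $c\Ad_gx=x$.
\item Let $\gamma:\check G\theta\times\BC\to\BC^2$ be the map $(g,\bb)\mapsto(\bb,g\bb)$, and let $\mathrm{pr}$ be the projection to $\check G\theta$. We put
$$\Ch_{\fa,c}=\mathrm{pr}_*\circ\tr_{\fa_1\oplus\fa_2,\Gamma_c}\circ\gamma^*:\Coh^{\gr}(\St_\fa)\to\Coh^{\gr}(\Par_c).$$
\end{itemize}
\end{nota}

In other words, $\Ch_{\fa,c}$ is pull-back followed by push-forward along
$$\St_\fa\xleftarrow{\ \delta_\fa\ }\widetilde\Par_{\fa,c}=\{(g,\bb,x):x\in\fa,\ c\Ad_gx=x\}\longrightarrow\Par_c,$$
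where the equation is imposed in the derived sense. For $c=q^{\pm1}$, the quotient of $\Par_c$ by $\check G$ is a stack of unipotent Langlands parameters. Everything will follow from the identity
$$\Gamma_c^\perp=\Gamma_{c^{-1}}.$$

We also need the kernels of \cite{Ri,BR}. For a simple reflection $s\in W$, let $\BC_s\subset\BC^2$ be the variety of pairs contained in a common parabolic $\mathfrak p$ of type $s$. Let $\fu$ be the nilradical of $\mathfrak p$, and write $\mathfrak p/\fu=\mathfrak z\oplus\mathfrak{sl}_2$. The two Borel subalgebras give two lines in the standard representation of $\mathfrak{sl}_2$. Their product is a line $L_s$ in its symmetric square, which is $\mathfrak{sl}_2$.

\begin{nota}
Let $\ff_s\subset\bb_1\cap\bb_2$ be the preimage of $\mathfrak z\oplus L_s$ in $\mathfrak p$. It is a vector bundle of rank $N+r-1$ on $\BC_s$, and its two maps to $\ft$ satisfy $t_2=s\,t_1$. We write $Y_s$ for its total space, and $Y'_s$ for the fibre at $0$ of the flat map $t_1:Y_s\to\ft$.
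\end{nota}

\begin{theo}[Bezrukavnikov, Zhu]\label{theo-BZ}
There are a number $c\in\{q,q^{-1}\}$, fixed by the conventions, and an equivalence of monoidal stable $\infty$-categories $\Bm:\HS\simeq\Coh(\St_\n)$ with the following properties.
\begin{enumerate}
\item For every $\theta$, it intertwines $\theta\sigma_0$ with the automorphism given by $x\mapsto c\,\theta(x)$.
\item It takes the central object $Z_V$ and the sheaves $\mathcal W_\lambda$, $\nabla_s$, $\Delta_s$ to the objects underlying
\begin{equation}\label{eq-gen}
V\otimes\OC_{\dg},\qquad\OC_{\dg}(\lambda),\qquad\OC_{Y'_s}\langle1\rangle,\qquad L_s\otimes\OC_{Y'_s}\langle1\rangle.
\end{equation}
\item The functors $\Ch^+$ and $\Ch_{\n,c}$ identify the categorical traces of these two automorphisms with full subcategories of the sheaves on $\Isoc^+$ and of $\Coh(\Par_c)$.
\end{enumerate}
\end{theo}

For (1) and (2) see \cite[Theorem 1, Proposition 53 and \S11]{Bez} and \cite[\S5]{Zhu}. Part (3) is the construction of the unipotent equivalence in \cite[Theorems 1.6--1.7 and \S\S4--5]{Zhu}; for its coherent half see also \cite{BCHN}. We have passed from the group to the Lie algebra by the exponential. The $*$ and $!$ conventions on the coherent side differ by a shift, because the Springer resolution has trivial canonical bundle.

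From now on $c$ is the number in the theorem. The centre $Z(\check G)$ acts on $\Par_{c^\eps}$ and on $\widetilde\Par_{\fa,c^\eps}$ by translating $g$, and $\delta_\fa$ is invariant. So $Z(\check G)$ acts on the morphisms between objects in the image of $\Ch_{\fa,c^\eps}$.

\begin{coro}\label{coro-L}
For each $\eps$ there is a fully faithful functor $\Lm_\eps$ from the category generated by the image of $\Ch^\eps$ to $\Coh(\Par_{c^\eps})$, with $\Lm_\eps\Ch^\eps=\Ch_{\n,c^\eps}\Bm$ and $\Lm_\eps T_V=V\otimes\Lm_\eps$. It has the following properties.
\begin{enumerate}
\item Lift each braid sheaf to $\Coh^{\gr}(\St_\n)$ as a convolution of objects \eqref{eq-gen}. Then $\Lm_\eps$ takes $\Hom^i_\eps(A,Z_V*B)_j$ onto the morphisms of degree $i$ and weight $j$.
\item An element $z\in Z(\check G)$ multiplies $T_w\in\HB_\tau$ by $\bar w(z)^{\pm1}$, where $\bar w$ is the image of $w$ in $\Omega=X^*(Z(\check G))$. The sign does not depend on $\eps$.
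\end{enumerate}
\end{coro}

\begin{proof}
Part (1) of the theorem, applied to $\theta^{-1}$, shows that $\Bm$ intertwines $\sigma_-$ with $x\mapsto c^{-1}\theta(x)$. Part (3) for $G^-$ gives the corresponding statement for these automorphisms, by inversion on $LG$ and by exchanging the factors of $\St_\n$. We let $\Lm_\eps$ be the trace of $\Bm$. Both properties follow from the functoriality of traces.

For (1), the automorphism $\sigma_0^m$ is a power of $\sigma_\eps$, and it corresponds to the homothety of ratio $c^m$. So a grading on $\Bm(A)$ gives a Weil structure on $A$, and Frobenius acts by $q^{\pm mj/2}$ on morphisms of weight $j$, both before and after taking traces. The sign is $+$. Indeed the logarithm of the monodromy of $Z_V$ has Frobenius weight $-2$, and it corresponds to the action of $x$ on $V$, which is linear in $x$.

The first two objects in \eqref{eq-gen} give the normalized Weil structures by the construction of $\Bm$. For the other two the Weil structure is determined up to a scalar, which can be read from the maps $\nabla_s\to\Delta_1(-1/2)$ and $\Delta_1(1/2)\to\Delta_s$. These correspond to the restriction $\OC_{Y'_s}\langle1\rangle\to\OC_{\dg}\langle1\rangle$ and to the inclusion $\OC_{\dg}\langle-1\rangle\to L_s\otimes\OC_{Y'_s}\langle1\rangle$ of the sections vanishing on the total space of $\fu$. So the scalar is $1$.

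For (2), the action of $z$ is a monoidal automorphism of the identity functor of $\Coh(\St_\n)$. By \eqref{eq-gen}, it acts by $\omega(z)^{\pm1}$ on the sheaves supported on the component $\omega\in\Omega$ of $LG$. Composing it with $\sigma_\eps$ gives an automorphism of the trace which commutes with $\Ch^\eps$. On the coherent side this is translation of $g$ by $z^{\pm1}$. On the constructible side it is the twist by the corresponding character of $\pi_0(LG)=\Omega$.
\end{proof}

\subsection{Self-dual kernels}

Linear Koszul duality gives equivalences
$$\kappa:\Coh^{\gr}(\St_\n)\simeq\Coh^{\gr}(\St_\bb),\qquad\kappa:\Coh^{\gr}(\Par_c)\simeq\Coh^{\gr}(\Par_{c^{-1}}).$$
We normalize them as follows. Let $\OC(\rho)$ be the square root of $(\det\n)^{-1}$ on $\BC$. Its external square is equivariant for the adjoint group, and we put
$$\RC=\OC(\rho)\boxtimes\OC(\rho)\,[-N]\langle2N\rangle.$$
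The line bundle $\gamma^*\RC\otimes\Det(\n_1)$ lies in degree $0$ and weight $0$, and it is trivial on the fibres of $\mathrm{pr}$. It is therefore the pull-back of its direct image $\mathcal E$, an equivariant line bundle on $\check G\theta$.

\begin{nota}
We put $\kappa'=\RC\otimes\kappa$ on $\Coh^{\gr}(\St_\n)$, and $\Km=\mathcal E\otimes\kappa$ on $\Coh^{\gr}(\Par_c)$.
\end{nota}

The first formula of the next lemma is a covariant form of a result of \cite{MR2}.

\begin{lemm}\label{lem-compat}
There are natural isomorphisms
$$\kappa'(M*M')\simeq\kappa'M*\kappa'M',\qquad\Km\Ch_{\n,c}(M)\simeq\Ch_{\bb,c^{-1}}(\kappa'M).$$
\end{lemm}

\begin{proof}
Over $\BC^3$, consider the subbundles of $U\oplus U=\g^4$ given by $D\oplus D$ and by
$$R_\fa=\fa_1\oplus\fa_2\oplus\fa_2\oplus\fa_3,\qquad R'_\fa=\fa_1\oplus D\oplus\fa_3.$$
The derived intersection of $D\oplus D$ with $R'_\fa$ is the pull-back of $\St_\fa$ by $\mathrm{pr}_{13}$. This identification is compatible with $\kappa$. Indeed, for $\n$ it is the diagonal quasi-isomorphism
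$$[\g\to\g/\n_1\oplus\g/\n_3]\longrightarrow[\g^2\to\g/\n_1\oplus\g\oplus\g/\n_3],$$
whose transpose $[\bb_1\oplus\g\oplus\bb_3\to\g^2]\to[\bb_1\oplus\bb_3\to\g]$ is the identification for $\bb$.

Convolution is the external product over $\BC^3$, followed by $\tr_{R_\fa,R'_\fa}$ and by $\mathrm{pr}_{13*}$. We have $R_\n^\perp=R_\bb$, $(R'_\n)^\perp=R'_\bb$ and $R_\n/(R_\n\cap R'_\n)\simeq\n_2$. The first formula now follows from Lemma \ref{lem-transfer} and the equality $\RC_{12}\otimes\RC_{23}=\RC_{13}\otimes\Det(\n_2)^{-1}$.

For the second, apply the same lemma to $R=\n_1\oplus\n_2$ and $R'=\Gamma_c$. Their orthogonals are $\bb_1\oplus\bb_2$ and $\Gamma_{c^{-1}}$, and $R/(R\cap R')\simeq\n_1$. It remains to use $\mathcal E\otimes\Det(\n_1)^{-1}=\gamma^*\RC$.
\end{proof}

The duality leads from $\St_\n$ to $\St_\bb$, and we need a way back. For $v\in W$, let $\St^v$ be the derived preimage of the graph of $v$ under $\St_\bb\to\ft\times\ft$. The inclusion $\iota$ of $\St_\n$ factors as
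$$\St_\n\xrightarrow{\ i_v\ }\St^v\xrightarrow{\ k_v\ }\St_\bb.$$

\begin{defi}
An object $\widehat M\in\Coh^{\gr}(\St_\bb)$ is a \emph{deformation} of $M\in\Coh^{\gr}(\St_\n)$ if there are $v\in W$ and $M^v\in\Coh^{\gr}(\St^v)$ with $\widehat M\simeq k_{v*}M^v$ and $M\simeq i_v^*M^v$. We call $M$ \emph{self-dual} if $\kappa'M$ is a deformation of $M$.
\end{defi}

\begin{prop}\label{prop-selfdual}
The graded lift of every braid sheaf is self-dual.
\end{prop}

\begin{proof}
Objects on $\St^v$ and $\St^{v'}$ can be convolved, and the result lives on $\St^{v'v}$. This operation commutes with push-forward to $\St_\bb$. It is defined over $\ft$, through the first coordinate, so by base change it commutes with restriction to $0\in\ft$. Hence a convolution of deformations is a deformation of the convolution. By Lemma \ref{lem-compat}, it suffices to treat the last three objects in \eqref{eq-gen}. Twisting by a line bundle from the base commutes with the constructions below, so we are left with $\OC_{\dg}$ and $\OC_{Y'_s}\langle1\rangle$.

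We present $\St_\n$ by $E=[\g\to\g/\n_1\oplus\g/\n_2]$. Then $E^\dagger=[\bb_1\oplus\bb_2\to\g]$, with differential $y_1-y_2$. By (K1) we may compute over the diagonal or over $\BC_s$, using formula \eqref{eq-cycle}.

Over the diagonal, $\OC_{\dg}$ is attached to the subcomplex $[\n\to0]$. Its annihilator is $[\bb\oplus\bb\to\bb]\simeq\bb$, and $\Det(\n)$ cancels $\RC$. Hence $\kappa'\OC_{\dg}$ is the unit of $\St_\bb$, which is a deformation of $\OC_{\dg}$ with $v=1$.

Over $\BC_s$, the sheaf $\OC_{Y'_s}$ is attached to the subcomplex $C=[\ff_s\to\ft]$, where $\ft$ is embedded by $t\mapsto(t,st)$. Its annihilator is
$$C^\perp=\Bigl[\{(y_1,y_2)\in\bb_1\oplus\bb_2:\ t_2(y_2)=s\,t_1(y_1)\}\xrightarrow{\ y_1-y_2\ }\ff_s^\perp\Bigr].$$
The two terms have ranks $2N+r$ and $N+1$. Off the diagonal, the image of the differential contains $\n_1+\n_2$. On the diagonal, it is the preimage of $(1-s)\ft$ in $\bb$. Both spaces have dimension $N+1$, so the differential is surjective. Its kernel has rank $N+r-1$ and contains the subbundle $\ff_s$. Hence $C^\perp\simeq\ff_s$.

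The complex $C$ has rank $N-1$ and determinant $\det\fu\otimes L_s$. The square of this line bundle is $\det\n_1\otimes\det\n_2$, and the equivariant Picard group of $\BC_s$ has no torsion. Therefore $\Det(C)\otimes\RC=\OC[-1]\langle2\rangle$. By \eqref{eq-cycle} and \eqref{eq-shift},
$$\kappa'\bigl(\OC_{Y'_s}\langle1\rangle\bigr)=\OC_{Y_s}[-1]\langle2\rangle[1]\langle-1\rangle=\OC_{Y_s}\langle1\rangle.$$
Since $t_2=s\,t_1$ on $Y_s$ and $t_1$ is flat, this is a deformation of $\OC_{Y'_s}\langle1\rangle$ with $v=s$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}

The next lemma is the coherent counterpart of Lang's theorem. Its last two parts will be used in \S\ref{para-refl}, and in them we forget the weights. We omit the index $c^{-1}$.

\begin{lemm}\label{lem-lang}
There are morphisms, natural in $\widehat M\in\Coh(\St_\bb)$,
$$\Ch_\n(\iota^*\widehat M)[-r]\xrightarrow{\ \eta'\ }\Ch_\bb(\widehat M)\xrightarrow{\ \eta\ }\Ch_\n(\iota^*\widehat M),$$
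such that the following holds whenever $\widehat M$ is a deformation of $M$.
\begin{enumerate}
\item There is an isomorphism of graded objects $\beta:\Ch_\bb(\widehat M)\simeq\Ch_\n(M)$.
\item We have $\beta=\Ch_\n(\pi)\circ\eta$ for a morphism $\pi:\iota^*\widehat M\to M$ whose fibre is an iterated extension of objects $M[a]$ with $a\geq1$.
\item We have $\beta^{-1}=\eta'\circ\Ch_\n(\pi')$ for a morphism $\pi':M\to\iota^*\widehat M[-r]$ whose cone is an iterated extension of objects $M[-a]$ with $a\geq1$.
\end{enumerate}
\end{lemm}

\begin{proof}
The inclusion $e:\widetilde\Par_\n\to\widetilde\Par_\bb$ is the derived zero locus of the map to $\ft$, so $e^!\simeq e^*[-r]$. We also have $\delta_\bb e=\iota\delta_\n$. We obtain $\eta'$ and $\eta$ by applying $e_*e^!\to\mathrm{id}\to e_*e^*$ to $\delta_\bb^*\widehat M$ and pushing forward to $\Par$.

The map $\delta_\bb$ lies over the graph of $c^{-1}\theta$ in $\ft\times\ft$. Since $v^{-1}\theta$ has finite order and $c$ is not a root of unity, this graph meets the graph of $v$ transversally, at $0$ only. So the square
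$$\begin{array}{ccc}
\widetilde\Par_\n&\xrightarrow{\ e\ }&\widetilde\Par_\bb\\[2pt]
{\scriptstyle i_v\delta_\n}\big\downarrow&&\big\downarrow{\scriptstyle\delta_\bb}\\[2pt]
\St^v&\xrightarrow{\ k_v\ }&\St_\bb
\end{array}$$
is derived cartesian. Base change gives $\delta_\bb^*k_{v*}M^v\simeq e_*\delta_\n^*M$, whose push-forward is $\beta$.

Let $\pi$ be the restriction to $\St_\n$ of the counit $k_v^*k_{v*}M^v\to M^v$. The formula in (2) is then the definition of the base change map.

Let $\pi'$ be the restriction of the unit $M^v\to k_v^!k_{v*}M^v\simeq k_v^*k_{v*}M^v[-r]$. Here we trivialize the determinant of the constant normal bundle of $k_v$ compatibly with that of $e$. This unit pulls back to the unit of the adjunction $(e_*,e^!)$, so the formula in (3) is a triangle identity.

Finally, $k_v$ is the derived zero locus of $r$ functions. So $k_v^*k_{v*}M^v$ has a filtration with graded pieces $M^v\otimes\bigwedge^a\ft^\vee[a]$ for $0\leq a\leq r$. The counit and the unit are the maps given by its two ends.
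\end{proof}

We can now prove the proposition. For each braid sheaf $A$, fix a graded lift, again written $A$, and a presentation of $\kappa'A$ as a deformation of $A$. Lemma \ref{lem-compat}, Proposition \ref{prop-selfdual} and Lemma \ref{lem-lang} give
\begin{equation}\label{eq-key}
\Km\Ch_{\n,c}(A)\simeq\Ch_{\bb,c^{-1}}(\kappa'A)\xrightarrow[\ \sim\ ]{\beta_A}\Ch_{\n,c^{-1}}(A).
\end{equation}
The equivalence $\Km$ commutes with $V\otimes-$. By \eqref{eq-shift} it takes the morphisms of degree $i$ and weight $j$ bijectively to those of degree $i-j$ and weight $-j$. Corollary \ref{coro-L} turns this into the isomorphisms of Proposition \ref{prop-main}. They are multiplicative and semilinear because $\Km$ is a functor. \qed

\section{The involution on Hecke algebras}\label{para-invol}

Fix $\tau\in\Omega$, and let $\alpha=\alpha_\tau$ be the automorphism of $\HB_\tau$ given by Proposition \ref{prop-main}. We omit $\Bm$ and $\Lm_\eps$ from the notation.

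\subsection{Simple reflections}\label{para-refl}

\begin{prop}\label{prop-refl}
For every orbit $K$ with $W_K$ finite, we have $\alpha(T_K)=-q_KT_K^{-1}$.
\end{prop}

Let $P\subset J_\tau$ be the parahoric subgroup of type $K$, and let $\HS_K$ be the full subcategory of sheaves supported on the cells of $W_K\tau$. By Lang's theorem, the restriction of $\mathrm{Nt}$ to these cells factors through the classifying stack of $P$. So on $\HS_K$ we have
$$\Ch^\eps=i_{\tau*}\circ\ind_P^{J_\tau}\circ\ch^\eps,$$
where $\ch^\eps$ is the Deligne--Lusztig functor of the reductive quotient of $P$.

\begin{defi}
For $A,B\in\HS_K$, a morphism $\Ch^\eps A\to\Ch^\eps B[i]$ is \emph{local} if it is induced by a morphism $\ch^\eps A\to\ch^\eps B[i]$.
\end{defi}

Local morphisms are stable under composition, and they include the images of the morphisms of $\HS_K$.

\begin{lemm}\label{lem-local}
Let $f:A\to B$ be a morphism of pure weight between braid sheaves in $\HS_K$. If $A$ or $B$ is $\Delta_\tau$, then $\Km(\Ch^+f)$ is local.
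\end{lemm}

\begin{proof}
Write $\widehat A$, $\widehat B$ and $\widehat f$ for the images under $\kappa'$, and omit the shift on the target of $\widehat f$. By \eqref{eq-key},
$$\Km(\Ch^+f)=\beta_B\circ\Ch_\bb(\widehat f)\circ\beta_A^{-1}.$$
By Lemma \ref{lem-lang}, $\iota^*\widehat A$ and $\iota^*\widehat B$ belong to $\HS_K$.

Suppose that $A=\Delta_\tau$. Part (2) of that lemma and the naturality of $\eta$ give
$$\Km(\Ch^+f)=\Ch^-(\pi_B\circ\iota^*\widehat f)\circ(\eta\,\beta_A^{-1}),$$
and $\eta\,\beta_A^{-1}$ is a section of $\Ch^-(\pi_A)$. The fibre of $\pi_A$ is built from objects $\Delta_\tau[a]$ with $a\geq1$, and $\Pi^-_\tau$ has no endomorphisms of non-zero degree. So $\Ch^-(\pi_A)$ has exactly one section. For the same reason $\ch^-(\pi_A)$ has a section. Hence $\eta\,\beta_A^{-1}$ is local, and so is $\Km(\Ch^+f)$.

Suppose that $B=\Delta_\tau$. Part (3) gives
$$\Km(\Ch^+f)=(\beta_B\,\eta')\circ\Ch^-(\iota^*\widehat f[-r]\circ\pi'_A),$$
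and $\beta_B\,\eta'$ is a retraction of $\Ch^-(\pi'_B)$. The cone of $\pi'_B$ is built from objects $\Delta_\tau[-a]$ with $a\geq1$. As before, the retraction is unique and it is local.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-refl}]
The reductive quotient of $P$ has relative semisimple rank one. So $\ch^\eps(\Delta_\tau)=\Lambda[P/I_\tau]$ is the sum of the trivial representation $\mathbf 1$ and the Steinberg representation $\mathbf{St}$. The idempotent $e_K=(1+T_K)/(1+q_K)$ projects $\Pi^\eps_\tau$ onto the summand induced from $\mathbf 1$.

Choose $s\in K$, and let $X$ be the corresponding Deligne--Lusztig curve. It is smooth and affine, it is irreducible because $K$ is a single orbit, and its boundary is $P/I_\tau$. Up to Tate twists,
$$\ch^\eps(\Delta_{s\tau})=R\Gamma_c(X,\Lambda)[1],\qquad\ch^\eps(\nabla_{s\tau})=R\Gamma(X,\Lambda)[1].$$
Let $u:\Delta_\tau\to\Delta_{s\tau}$ and $u':\nabla_{s\tau}\to\Delta_\tau$ be the natural morphisms. Both have degree $0$ and weight $-1$.

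The map $\ch^+(u)$ is the boundary map $\Lambda[P/I_\tau]\to H^1_c(X)$, whose kernel is $\mathbf 1$. The map $\ch^+(u')$ is the residue map $H^1(X)\to\Lambda[P/I_\tau]$, whose image is $\mathbf{St}$. Hence
$$\{h:\Ch^+(u)\,h=0\}=e_K\HB_\tau,\qquad\{h:h\,\Ch^+(u')=0\}=\HB_\tau e_K.$$

The images of these two morphisms under $\Km$ are non-zero and have degree $1$. By Lemma \ref{lem-local} they are induced by non-zero $P$-equivariant maps
$$\mathbf 1\oplus\mathbf{St}\to H^2_c(X)=\mathbf 1,\qquad\mathbf 1=H^0(X)\to\mathbf 1\oplus\mathbf{St}.$$
Their annihilators are therefore $(1-e_K)\HB_\tau$ and $\HB_\tau(1-e_K)$. By semilinearity,
$$\alpha(e_K)\HB_\tau=(1-e_K)\HB_\tau,\qquad\HB_\tau\alpha(e_K)=\HB_\tau(1-e_K).$$
It follows that $\alpha(e_K)=(1-e_K)\alpha(e_K)=1-e_K$. This says that $\alpha(T_K)=q_K-1-T_K=-q_KT_K^{-1}$.
\end{proof}

\subsection{Elements of length zero}

\begin{prop}\label{prop-omega}
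There is a character $\chi_\tau$ of $\Omega^\theta$ such that $\alpha(T_\omega)=\chi_\tau(\omega)T_\omega$.
\end{prop}

\begin{proof}
The map $\gamma$, the bundles $\Gamma_{c^{\pm1}}$ and the line bundle $\mathcal E$ are invariant under translation by $Z(\check G)$. Hence so is the construction of \eqref{eq-key}, and $\alpha$ commutes with the action of $Z(\check G)$. By Corollary \ref{coro-L}(2), $\alpha$ preserves the grading of $\HB_\tau$ by $\Omega^\theta$.

So $\alpha(T_\omega)=h_\omega T_\omega$, where $h_\omega$ is a unit of the subalgebra $\HB^0_\tau$ generated by the $T_K$. By Proposition \ref{prop-refl}, $T_\omega$ and $\alpha(T_\omega)$ both conjugate $\alpha(T_K)$ to $\alpha(T_{\omega(K)})$. Thus $h_\omega$ is central in $\HB^0_\tau$.

By Bernstein's theorem, this centre is the ring of invariants of the finite relative Weyl group in the group algebra of the translation lattice of $W_{\mathrm{aff}}^{\tau\theta}$. The units of that group algebra are the multiples of monomials, and the lattice has no non-zero invariant vector. So $h_\omega\in\Lambda^\times$, and it is multiplicative in $\omega$.
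\end{proof}

This completes the proof of Theorem \ref{theo-main}.

\subsection{Weights and Newton strata}

\begin{coro}\label{coro-weights}
For all $\tau,\tau'\in\Omega$ and all $V$, the weights of $\HH^i_+(\tau,\tau',V)$ are at most $i$. Moreover there is an isomorphism, semilinear for $(\alpha_{\tau'},\alpha_\tau)$,
$$\HH^0_+(\tau,\tau',V)\simeq\bigoplus_{i\geq0}\HH^i_-(\tau,\tau',V)_i,$$
which takes the part of weight $-i$ to the term of degree $i$.
\end{coro}

\begin{proof}
Zhu proves that, for basic isocrystals, the coherent complexes attached to the objects $\Pi^+_\tau$ are sheaves in degree $0$ \cite[\S1.2 and \S5]{Zhu}. So $\HH^i_+(\tau,\tau',V)=0$ for $i<0$. The same result for $G^-$ gives this vanishing for $\eps=-$.

If $\HH^i_+(\tau,\tau',V)_j\neq0$, then $\HH^{i-j}_-(\tau,\tau',V)\neq0$ by the theorem, so $j\leq i$. The isomorphism is the theorem in degree $0$, summed over the weights.
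\end{proof}

\begin{coro}\label{coro-nonbasic}
Let $x$ be $\theta$-straight, not necessarily basic. Let $B$ be a central sheaf $Z_V$ or a braid sheaf, and put
$$C^i_\eps=H^{i+\ell(x)}\bigl(i_x^!\Ch^\eps B\bigr)(\ell(x)/2)^{I_x}.$$
Then $(C^i_+)_j\simeq(C^{i-j}_-)_{-j}$. For $B=Z_V$ this isomorphism is semilinear for the automorphism $\alpha_1$ of the Iwahori--Hecke algebra of $G$.
\end{coro}

\begin{proof}
Combine \eqref{eq-stalk} with Proposition \ref{prop-main} for $A=\Delta_x$.
\end{proof}

For a non-basic local Shimura variety of dimension $d$, the centre of symmetry is thus in degree and weight $d+\ell(x)$. For $B=\Delta_y$ with $y$ straight, the corollary concerns the costalks along one Newton stratum of the extension by zero of $\ind_{I_y}^{J_y}\Lambda$ from another. These extensions are the analogues, for a general group, of the sheaves $j_!\mathcal L$ attached to Harris--Taylor local systems in \cite{Bo1,Bo2}.

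\rem Two known computations give a check on the normalizations.
\begin{itemize}
\item For the Lubin--Tate space of height $n$, the Iwahori part in degree $n-1+a$ has weight $2a$, and it is attached to the hook partition $(a+1,1^{n-1-a})$. So $(i,j)=(a,2a-n+1)$. The symmetry replaces $a$ by $n-1-a$, which transposes the hook.
\item Consider the Deligne--Lusztig variety of the full twist for a split group. By \cite{BDR}, the principal series representation attached to a character $E$ of $W$ occurs at $(i,j)=(2N-2A_E,\,2N-2a_E-2A_E)$, where $a_E$ and $A_E$ are Lusztig's invariants. The pair $(i-j,-j)$ is the one attached to $E\otimes\mathrm{sgn}$, whose invariants are $N-A_E$ and $N-a_E$.
\end{itemize}

\appendix

\section{Reminders on linear Koszul duality}

\subsection{For two-term complexes}

Let $S$ be a smooth quasi-projective $\check G$-variety, and let $E=[E^0\to E^1]$ be a complex of equivariant vector bundles on $S$. Let $\Vm(E)=\operatorname{Spec}\Sym(E^\vee)$ be its derived kernel. We give $E^\vee$ weight $-2$. We write $\Coh^{\gr}(\Vm(E))$ for the derived category of equivariant graded dg-modules with finitely generated cohomology. The shift $\langle a\rangle$ raises weights by $a$. A morphism $M\to M'$ of degree $i$ and weight $j$ is a graded morphism $M\to M'[i]\langle-j\rangle$.

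\begin{nota}
We put $E^\dagger=E^\vee[-1]$. If $n=\operatorname{rk}E^0-\operatorname{rk}E^1$, we put $\Det(E)=\det(E)[n]\langle-2n\rangle$.
\end{nota}

Let $o$ be the zero section. The complex $o^!M$ is a module over $\Sym(E[-1])$. Moving its part of degree $i$ and weight $j$ to degree $i-j$ and weight $-j$ gives a module $\kappa(M)$ over $\Sym(E[1])$. By \cite{MR1} and \cite[\S1]{MR2}, this defines an equivalence
$$\kappa:\Coh^{\gr}(\Vm(E))\simeq\Coh^{\gr}(\Vm(E^\dagger)).$$
The functor of those papers is contravariant; ours is its composite with Grothendieck duality. By definition, $\kappa(o_*\OC_S)=\OC_{\Vm(E^\dagger)}$ and
\begin{equation}\label{eq-shift}
\kappa(M\langle a\rangle)=\kappa(M)[a]\langle-a\rangle.
\end{equation}

We use three compatibilities, cf.\ \cite[\S3]{MR2}.
\begin{itemize}
\item[(K1)] The functor $\kappa$ commutes with pull-back and proper push-forward on the base, with tensoring by vector bundles from the base, and with external products. This is visible on the Koszul complex which computes $o^!$.
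\item[(K2)] Let $0\to C\to E\xrightarrow{p}Q\to0$ be a termwise exact sequence of such complexes. Then $\kappa\,p^!\simeq p^\dagger_*\,\kappa$, because $o^!p^!=o^!$. Equivalently, $\kappa\,p^*\simeq\Det(C)\otimes p^\dagger_*\,\kappa$.
\item[(K3)] If moreover $C^0=0$, then $p$ and $p^\dagger$ are closed immersions of finite Tor-dimension. Taking left adjoints in (K2) gives $\kappa\,p_*\simeq p^{\dagger*}\kappa$.
\end{itemize}
Write $C^\perp=Q^\dagger\subset E^\dagger$ for the annihilator of $C$. Applying (K2) to $o_*\OC_S$ gives
\begin{equation}\label{eq-cycle}
\kappa(\OC_{\Vm(C)})\simeq\Det(C)\otimes\OC_{\Vm(C^\perp)}.
\end{equation}

\subsection{For intersections of subbundles}

Let $U$ be an equivariant vector bundle with a non-degenerate symmetric form, and let $D=D^\perp$ be a subbundle. For a subbundle $R$, the derived intersection $D\times_UR$ is $\Vm([D\to U/R])$. The dual complex is $[R^\perp\to U/D]$, which presents $D\times_UR^\perp$.

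\begin{defi}
Let $R$ and $R'$ be subbundles such that $R\cap R'$ has constant rank. The \emph{transfer}
$$\tr_{R,R'}:\Coh^{\gr}(D\times_UR)\to\Coh^{\gr}(D\times_UR')$$
is pull-back to $D\times_U(R\cap R')$ followed by push-forward.
\end{defi}

\begin{lemm}\label{lem-transfer}
There is a natural isomorphism
$$\kappa\circ\tr_{R,R'}\simeq\Det\bigl(R/(R\cap R')\bigr)^{-1}\otimes\tr_{R^\perp,R'^\perp}\circ\kappa.$$
\end{lemm}

\begin{proof}
The map $[D\to U/(R\cap R')]\to[D\to U/R]$ is termwise surjective, with kernel $R/(R\cap R')$ in degree $1$, and likewise for $R'$. By (K2) and (K3), $\kappa\circ\tr_{R,R'}$ is the stated twist of the following composite: apply $\kappa$, push forward to $D\times_U(R^\perp+R'^\perp)$, and pull back to $D\times_UR'^\perp$. The subbundles $R^\perp$ and $R'^\perp$ are transverse in their sum. By base change, the last two steps compose to $\tr_{R^\perp,R'^\perp}$.
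\end{proof}

\end{document}
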